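\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\FT}{F_N^{\mathrm{TAP}}}
\newcommand{\qp}{q_{\mathrm{P}}}
\newcommand{\ap}{\alpha_{\mathrm{P}}}
\newcommand{\wP}{w_{\mathrm{P}}}
\newcommand{\zP}{z_{\mathrm{P}}}
\newcommand{\hw}{\hat w}
\newcommand{\bK}{\bar K}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title{On Plefka's conjecture in the Sherrington--Kirkpatrick model}
\author{Claude}
\date{Autonomous unpublished manuscript}
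\maketitle

\begin{abstract}
Plefka's conjecture states that the free energy of the Sherrington--Kirkpatrick model with Ising spins is the maximum of the TAP free energy over the magnetizations that satisfy Plefka's condition. We prove it at every temperature when there is no external field, and for every external field when the inverse temperature $\beta$ is at most $9/4$. For arbitrary temperature and field, we prove the same formula with one more explicit constraint, $\beta^2(1-q)\le 9/4$, on the self-overlap $q$. None of these constraints involves the Parisi measure.
\end{abstract}

\section{Introduction and main results}

Thouless, Anderson and Palmer \cite{TAP} proposed to compute the free energy of the Sherrington--Kirkpatrick (SK) model from an explicit function of the local magnetizations. This function comes from an expansion that is valid only in a part of the cube $[-1,1]^N$, and Plefka \cite{Plefka} derived a simple condition for its convergence. The resulting prediction, known as Plefka's conjecture, is that the free energy is the maximum of the TAP free energy under this condition.

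Chen and Panchenko \cite{CP} proved a formula of this kind for all mixed $p$-spin models, under a different constraint: the self-overlap must lie to the right of the support of the Parisi measure. They asked whether Plefka's condition could be used instead. Chen, Panchenko and Subag \cite{CPS} then computed a generalized TAP correction and showed that it equals the classical one exactly when a continuous family of inequalities holds. This gives a classical TAP representation on the region defined by those inequalities. They showed that this region is contained in Plefka's, and they left the conjecture open. The analogous statement for spherical spins was proved by Belius and Kistler \cite{BK} and extended to general interaction matrices by Belius, Briend and Fomichov \cite{BBF}. For Ising spins at high temperature, Belius \cite{Belius} bounded the free energy from above by a TAP maximum, and Gayrard \cite{Gayrard} obtained a variational formula for a modified TAP functional in a part of the replica symmetric region. To our knowledge, the conjecture for Ising spins was not known anywhere in the phase of broken replica symmetry.

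In this paper we prove the conjecture at all temperatures in zero field (Theorem \ref{thm1}). With an external field, we prove it for $\beta\le 9/4$, and for larger $\beta$ we prove it with one additional constraint (Theorem \ref{thm2}).

\subsection{TAP free energy under Plefka's condition}

Let $\beta>0$, $h\in\R$, and let $(g_{ij})$ be i.i.d.\ standard Gaussian random variables. The Hamiltonian and the limiting free energy are
\[
H_N(m)=\frac{\beta}{\sqrt{2N}}\sum_{i,j\le N}g_{ij}m_im_j+h\sum_{i\le N}m_i,
\qquad
F=\lim_{N\to\infty}\frac1N\,\e\log\sum_{\sigma\in\{-1,1\}^N}e^{H_N(\sigma)} .
\]
For $m\in[-1,1]^N$, set $q=N^{-1}\sum_i m_i^2$ and
\[
w_N(m)=\frac{\beta^2}{N}\sum_{i\le N}(1-m_i^2)=\beta^2(1-q),
\qquad
\rho_N(m)=\frac{\beta^2}{N}\sum_{i\le N}(1-m_i^2)^2 .
\]
With $I(x)=\frac{1+x}{2}\log\frac{1+x}{2}+\frac{1-x}{2}\log\frac{1-x}{2}$, the TAP free energy is
\[
\FT(m)=\frac{H_N(m)}{N}-\frac1N\sum_{i\le N}I(m_i)+\frac{\beta^2}{4}(1-q)^2 ,
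\]
and Plefka's condition is $\rho_N(m)<1$.

\begin{theorem}\label{thm1}
If $h=0$ then, for every $\beta>0$,
\begin{equation}\label{conj}
F=\lim_{N\to\infty}\e\sup_{m\in[-1,1]^N:\ \rho_N(m)<1}\FT(m).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
For every $\beta>0$ and $h\in\R$,
\[
F=\lim_{N\to\infty}\e\sup_{m\in[-1,1]^N:\ \rho_N(m)<1,\ w_N(m)\le 9/4}\FT(m).
\]
In particular, \eqref{conj} holds for every $h$ when $\beta\le 9/4$.
\end{theorem}

The last statement follows because $w_N^2\le\beta^2\rho_N$. Both formulas also hold with $\rho_N\le 1$ in place of $\rho_N<1$, and the suprema converge almost surely by Gaussian concentration.

\begin{remark}
Theorem \ref{thm1} cannot be obtained by comparing the classical and generalized corrections point by point. Suppose that $1-m_i^2=1/\beta$ for all $i$, so that $\rho_N(m)=1$. The classical correction is then at least $1/4$. The generalized one tends to $0$ as $\beta\to\infty$, as one sees by taking the zero order parameter in the formula of \cite{CPS}. One has to show that the energy of every such $m$ is low enough to make up the difference.
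\end{remark}

\begin{remark}
We do not settle \eqref{conj} when both $h\ne0$ and $\beta>9/4$. In that range we only have Theorem \ref{thm2}. Also, our proofs use the Parisi formula, so they do not give the direct derivation that is also asked for in \cite{CP}.
\end{remark}

\subsection{Outline of the proof}

The main work is the upper bound. We attach a Lagrange multiplier $K\ge0$ to Plefka's condition and apply the Parisi formula for soft spins from \cite{CP}. This gives a bound that depends on $w=w_N(m)$ and equals $F$ at the edge of the support of the Parisi measure. If the bound exceeded $F$ for a larger $w$, a suitable maximizer would satisfy a system of first-order conditions, which we derive in Section \ref{sec3}. It is important that we limit the size of $K$ by an explicit function.

We then show that this system has no solution. For small $w$, Section \ref{sec4} uses a monotonicity property of the density of the optimal diffusion. For large $w$, Section \ref{sec5} uses a linear upper bound on this density (Lemma \ref{lemgap}). This bound is a rigorous one-sided version of the linear pseudogap in the distribution of local fields predicted in \cite{TAP,SD}.

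The monotonicity properties in Lemma \ref{lemmon} are of a known type. The preservation of the concavity of $\Phi_x$ goes back to Panchenko \cite{Pan}. Lopatto \cite{LopAT,LopFRSB,LopField} compares the density with a tilted Gaussian density in his work on the de Almeida--Thouless line and on the support of the Parisi measure. In \cite{LopAT,LopField} he also controls the external field by a Gaussian comparison, as we do in Lemma \ref{lemfield}. We include proofs in the form needed here.

\section{The Parisi functional with Plefka's constraint}\label{sec2}

\subsection{The functional and the main estimate}

For $m\in[-1,1]$ we always write $v=1-m^2$. Given $L,K\in\R$, let
\[
f(x)=\max_{|m|\le1}\Bigl(mx-I(m)+\frac L2v-\frac K4v^2\Bigr).
\]
This function is even, convex and $1$-Lipschitz, and $0\le f(x)-|x|\to0$ as $|x|\to\infty$. An \emph{order parameter} is a bounded, nonnegative, nondecreasing, right-continuous function $\gamma$ on $[0,\beta^2)$, with the convention $\gamma(0-)=0$. For $z=(\gamma,L,K)$ and $0<w<\beta^2$, put $T=\beta^2-w$, let $\Phi$ solve
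\[
\Phi_t=-\tfrac12\bigl(\Phi_{xx}+\gamma(t)\Phi_x^2\bigr)\ \text{ on }[0,T)\times\R,\qquad \Phi(T,\cdot)=f,
\]
and define
\[
\PP(w,z)=\beta^2\Phi(0,h)-\frac12\int_0^Tt\gamma(t)\,dt-\frac{Lw}{2}+\frac K4+\frac{w^2}{4}.
\]

We use two results of \cite{CP}. The first is Theorem 5 there, applied with $S=[-1,1]$, $J=-I-Kv^2/4$, the multiplier $-L/2$, and time rescaled by $\beta^2$. It gives, for all $w$ and $z$,
\begin{equation}\label{guerra}
\lim_{\eps\downarrow0}\limsup_{N\to\infty}\e\sup_{|w_N(m)-w|<\eps}\Bigl(\beta^2\FT(m)-\frac K4\bigl(\rho_N(m)-1\bigr)\Bigr)\le\PP(w,z).
\end{equation}
Let $\ap$ be the distribution function of the Parisi measure, let $\qp<1$ be the largest point of its support, and put $\wP=\beta^2(1-\qp)$. The second result is Theorem 1 of \cite{CP}:
\begin{equation}\label{cp}
F=\lim_{\eps\downarrow0}\lim_{N\to\infty}\e\sup_{w_N(m)\le \wP+\eps}\FT(m)
=\lim_{\eps\downarrow0}\lim_{N\to\infty}\e\sup_{|w_N(m)-\wP|\le\eps}\FT(m).
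\end{equation}
When $\qp>0$, the Parisi formula \cite{Tal} says that $\PP(\wP,\zP)=\beta^2F$ for $\zP=(\ap(\cdot/\beta^2),0,0)$. The following proposition is proved in Sections \ref{sec3}--\ref{sec5}.

\begin{proposition}\label{prop}
Let $\wP<\bar w<\min(\beta,\beta^2)$, and suppose that $h=0$ or $\bar w\le9/4$. Then, for every $w\in[\wP,\bar w]$,
\[
\inf\{\PP(w,z):K\ge0\}\le\beta^2F .
\]
\end{proposition}

\subsection{The optimal diffusion}

We recall the standard properties of the Parisi PDE with a Lipschitz boundary condition; see \cite[Section 2.2]{CP} and \cite{ACunique,JTdyn}. The solution is even and convex in $x$, and $|\Phi_x|\le1$. It is smooth in $x$, with bounded derivatives when $t$ stays away from $T$. It depends continuously on $T$, $L$, $K$ and on $\gamma$, where order parameters with a common bound are given the $L^1$ topology. With $B$ a standard Brownian motion,
\begin{equation}\label{control}
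\Phi(0,h)=\max_{a}\e\Bigl[f\Bigl(h+\int_0^T\gamma a\,dt+B_T\Bigr)-\frac12\int_0^T\gamma a^2dt\Bigr],
\end{equation}
where $a$ runs over progressively measurable processes with $|a|\le1$. The maximum is attained at $a_t=\Phi_x(t,X_t)$, where
\[
dX_t=\gamma(t)\Phi_x(t,X_t)\,dt+dB_t,\qquad X_0=h .
\]
The process $\Phi_x(t,X_t)$ is a martingale with final value $f'(X_T)$. The functions
\[
\Delta(t)=\beta^2\e\Phi_x(t,X_t)^2-t,\qquad b(t)=\beta^2\e\Phi_{xx}(t,X_t)
\]
satisfy, for $t<T$,
\begin{equation}\label{ito}
\Delta'(t)=\beta^2\e\Phi_{xx}(t,X_t)^2-1,\qquad db(t)=-\gamma(t)\bigl(1+\Delta'(t)\bigr)dt .
\end{equation}

Let $p_t$ be $\beta^2$ times the even part of the density of $X_t$. The same quantity for $h+B_t$ is
\[
\phi_t(x)=\frac{\beta^2}{\sqrt{2\pi t}}\,e^{-(x^2+h^2)/(2t)}\cosh\frac{hx}{t}.
\]
By Girsanov's theorem and It\^o's formula, the law of $X$ on $[0,t]$ has density $\exp\int_0^t\gamma(r)\,d\Phi(r,X_r)$ with respect to the law of $h+B$. Integrating by parts, we get for $0<t\le T$,
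\begin{equation}\label{bridge}
\frac{p_t(x)}{\phi_t(x)}=\e\Bigl[\exp\int_{[0,t)}\bigl(\Phi(t,x)-\Phi(r,h+B_r)\bigr)\gamma(dr)\ \Big|\ |h+B_t|=|x|\Bigr].
\end{equation}
In particular, $p_t(x)$ is jointly continuous in $(t,x)$ and in all parameters. Since the drift is bounded, $p_t$ has Gaussian tails. Therefore the quantities
\[
\hw=\beta^2\e\bigl(1-f'(X_T)^2\bigr),\qquad
\rho=\beta^2\e\bigl(1-f'(X_T)^2\bigr)^2,\qquad
b=\int p_T(x)\,f''(dx)
\]
are continuous in $(w,z)$. Moreover, $\Delta(T)=w-\hw$ and $b(t)\to b$ as $t\uparrow T$. In this notation, the optimality conditions for the Parisi measure at $\qp$ (see \cite{ACprop,JTphase}) say that
\begin{equation}\label{stable}
\hw=\wP\quad\text{and}\quad\rho\le1\qquad\text{at }(w,z)=(\wP,\zP)
\end{equation}
if $\qp>0$. If $\qp=0$, they say that $h=0$ and $\beta\le1$.

Suppose now that $K\ge0$. The function
\[
x(m)=\artanh m+m(L-Kv)
\]
is convex on $[0,1)$ and vanishes at $0$. Let $m_0$ be its largest zero. For $x>0$, the maximizer $m=f'(x)$ is the unique solution of $x(m)=x$ in $(m_0,1)$. Hence $f'$ is concave on $(0,\infty)$ and has a jump of size $2m_0$ at the origin, and
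\begin{equation}\label{fform}
f(x(m))=\frac12\log\frac4v+L\Bigl(1-\frac v2\Bigr)-Kv\Bigl(1-\frac{3v}{4}\Bigr),\qquad m>m_0 .
\end{equation}
Define
\[
j=v(2-3v),\qquad s=(1+Lv+Kj)\,1_{\{|m|>m_0\}},\qquad
\la\psi\ra=\int_{-1}^1\psi(m)\,p_T\bigl(x(|m|)_+\bigr)\,dm .
\]
Since $s=vx'(m)\ge0$ for $m>m_0$, a change of variables gives
\[
b=\la1\ra,\qquad \hw=\la s\ra,\qquad\rho=\la vs\ra .
\]
We have $s^2=s(1+Lv+Kj)$ everywhere. Two applications of the Cauchy--Schwarz inequality then give
\begin{equation}\label{CS}
\hw^2\le b\bigl(\hw+L\rho+K\la js\ra\bigr),\qquad \la js\ra\le\rho\Bigl(2-\frac{3\rho}{\hw}\Bigr).
\end{equation}

\subsection{Derivatives and monotonicity}

\begin{lemma}\label{lemder}
For all $z=(\gamma,L,K)$ and $z'=(\gamma',L',K')$,
\begin{equation}\label{tangent}
\PP(w,z')-\PP(w,z)\ge\frac12\int_0^T(\gamma'-\gamma)\Delta\,dt+\frac{L'-L}{2}(\hw-w)+\frac{K'-K}{4}(1-\rho),
\end{equation}
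where $\Delta,\hw,\rho$ are evaluated at $z$. The right-hand side is the directional derivative of $\PP$ at $z$ toward $z'$. Furthermore, $\PP$ is locally Lipschitz in $w$, with left derivative
\begin{equation}\label{wder}
\partial_w\PP=\frac12\bigl(w-L-b+\gamma(T)(\hw-w)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{control} for $z'$, use the control $a$ that is optimal for $z$. Bound the new boundary condition from below by taking $m=f'(X_T)$ in its definition. Since $\e[ma_t]=\e a_t^2$, this gives \eqref{tangent}. Exchanging the two points and using the continuity of $\Delta,\hw,\rho$ identifies the directional derivative.

Next, let $\gamma\le C$ with $C>0$. Let $\Psi$ be the change in $\Phi$ when a bounded Lipschitz function $\varphi$ is added to $f$. By It\^o's formula, $\Psi(t,X_t)$ is a supermartingale and $e^{C\Psi(t,X_t)}$ is a submartingale. Hence
\[
\e\varphi(X_T)\le\Psi(0,h)\le C^{-1}\log\e e^{C\varphi(X_T)} .
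\]
By Duhamel's formula, increasing $T$ by $\eps$ amounts to the choice
\[
\varphi=P_\eps f-f+\frac12\int_0^\eps\gamma(T+r)P_r\bigl(\tilde\Phi_x(T+r,\cdot)^2\bigr)dr,
\]
where $P_r$ is the heat semigroup and $\tilde\Phi$ is the new solution. Here $0\le\varphi=O(\sqrt\eps)$. Since $p_T$ is bounded and continuous,
\[
\beta^2\e\varphi(X_T)=\frac\eps2\bigl(b+\gamma(T)(\beta^2-\hw)\bigr)+o(\eps).
\]
Thus $\e\varphi(X_T)^2=o(\eps)$, the two bounds on $\Psi(0,h)$ agree to first order, and \eqref{wder} follows. Finally, a continuous function with a locally bounded left derivative is locally Lipschitz.
\end{proof}

\begin{lemma}\label{lemmon}
Let $K\ge0$. The following statements hold on the half-line $x\ge0$.
\begin{itemize}
\item[(i)] For $0\le t<T$, the function $\Phi_{xx}(t,\cdot)$ is nonincreasing.
\item[(ii)] For $0<t\le T$ and $\theta\ge\gamma(t-)$, the function $e^{-\theta\Phi(t,\cdot)}p_t/\phi_t$ is nonincreasing.
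\item[(iii)] If $h=0$ and $0<t\le T$, the function $p_t/\phi_t$ is nondecreasing.
\end{itemize}
\end{lemma}

\begin{proof}
The transition density of $|B|$ is totally positive of order two. Hence the conditional law of the path $|h+B|$ given $|h+B_t|=x$ is stochastically increasing in $x$. Each $\Phi(r,\cdot)$ is nondecreasing on $[0,\infty)$, so (ii) follows from \eqref{bridge}.

For (i) and (iii), by continuity we may take $\gamma$ to be a step function that vanishes near $0$, and we may replace $f$ by $P_\eps f$. This keeps $f''$ symmetric and unimodal. The function $y=\Phi_{xxx}$ vanishes at $x=0$ and solves
\[
y_t+\tfrac12y_{xx}+\gamma\Phi_xy_x+3\gamma\Phi_{xx}y=0 ,
\]
so (i) follows from the maximum principle. When $h=0$, the ratio $r=p_t/\phi_t$ equals $1$ for small $t$ and solves
\[
r_t=\frac12r_{xx}-\Bigl(\frac xt+\gamma\Phi_x\Bigr)r_x+\gamma\Bigl(\frac xt\Phi_x-\Phi_{xx}\Bigr)r .
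\]
The drift is odd. By (i), the coefficient of $r$ is even and nondecreasing in $|x|$, and it grows at most linearly. In the Feynman--Kac formula, couple two copies of the diffusion so that their absolute values stay ordered. This proves (iii).
\end{proof}

\section{First-order conditions}\label{sec3}

For $\Lambda\in\R$, define
\[
\bigl(\bK(\Lambda),\lambda(\Lambda)\bigr)=
\begin{cases}
(0,\,0), & \Lambda\le1,\\[2pt]
\bigl(\frac{\Lambda^2-1}{9},\,\frac\Lambda9\bigr), & 1<\Lambda\le3,\\[4pt]
\bigl(\frac{\Lambda^2}{2}-\frac{65}{18},\,\frac\Lambda2\bigr), & \Lambda>3 .
\end{cases}
\]
The function $\bK$ is continuous and nondecreasing, and its left derivative is $2\lambda$. Define the sets of parameters
\[
Z_\Lambda=
\begin{cases}
\{\gamma\le1,\ L\ge0,\ 0\le K\le\bK(\Lambda)\}, & \Lambda\le3,\\
\{\gamma\le1+\beta,\ L\in\R,\ 0\le K\le\bK(\Lambda)\}, & \Lambda>3 .
\end{cases}
\]
The minimum of $\PP(w,\cdot)$ on $Z_\Lambda$ is attained. Indeed, $\gamma$ and $K$ range over compact sets, and the bound $f\ge\max(0,L/2-K/4)$ gives $\PP\ge\frac12\max(-Lw,LT)-\mathrm{const}$.

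\begin{lemma}\label{lemKKT}
If Proposition \ref{prop} fails, then there exist $w\in(\wP,\bar w]$, $\Lambda\in\R$ and a minimizer $z$ of $\PP(w,\cdot)$ on $Z_\Lambda$ with the following properties. First, $K=0$ if $\rho<1$. Second, $\hw\ge w$, with equality if $\Lambda>3$ or $L>0$. Finally,
\begin{align}
w&\ge\Lambda+\lambda(\Lambda)(\rho-1)_+,\quad\text{with equality if }\Lambda>3,\label{A}\\
L+b&<\Lambda+\hw-w .\label{B}
\end{align}
\end{lemma}

\begin{proof}
For $\eps>0$, consider on $[\wP,\bar w]\times\R$ the function
\[
\VV(w,\Lambda)=\min_{z\in Z_\Lambda}\PP(w,z)-\frac14(w-\Lambda)^2-\eps w .
\]
It is upper semicontinuous; at $\Lambda=3$ this holds because the sets $Z_\Lambda$ increase with $\Lambda$. It tends to $-\infty$ uniformly in $w$ as $|\Lambda|\to\infty$, so it attains its maximum at some point $(w,\Lambda)$. We have $\VV(\wP,\cdot)\le\beta^2F$, since $\zP$ belongs to every $Z_\Lambda$. If the proposition fails at $w'$, then $\VV(w',w')>\beta^2F$ for small $\eps$. Fix such an $\eps$. Then $w>\wP$.

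Take $w_n\uparrow w$ and minimizers $z_n\in Z_\Lambda$ at $w_n$. Along a subsequence, $z_n$ converges to a minimizer $z$ at $w$. The claims about $K$ and $\hw$ follow from the derivatives in $K$ and $L$ in Lemma \ref{lemder}. By \eqref{wder},
\[
0\le\VV(w,\Lambda)-\VV(w_n,\Lambda)\le\frac12\int_{w_n}^w\bigl(\Lambda-L_n-b+\gamma_n(\beta^2-u)(\hw-u)-2\eps\bigr)du,
\]
where $b$ and $\hw$ are evaluated at $(u,z_n)$. Divide by $w-w_n$ and let $n\to\infty$. In the limit, either $\hw=w$, or $\hw>w$ and $\gamma_n\le1$. In both cases we obtain \eqref{B}.

To prove \eqref{A}, let $\Lambda'$ be close to $\Lambda$, with $\Lambda'<\Lambda$ if $\Lambda=3$. For $z'\in Z_{\Lambda'}$, the first two terms on the right-hand side of \eqref{tangent} are nonnegative by the optimality of $z$. Also, $K=\bK(\Lambda)$ if $\rho>1$, and $K=0$ if $\rho<1$. Therefore
\[
\min_{Z_{\Lambda'}}\PP(w,\cdot)\ge\PP(w,z)-\frac14(\rho-1)_+\bigl(\bK(\Lambda')-\bK(\Lambda)\bigr).
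\]
Since $\VV(w,\Lambda')\le\VV(w,\Lambda)$, letting $\Lambda'\uparrow\Lambda$ gives the inequality in \eqref{A}. When $\Lambda>3$, letting $\Lambda'\downarrow\Lambda$ gives the reverse inequality.
\end{proof}

To prove Proposition \ref{prop}, we show that the conclusion of Lemma \ref{lemKKT} is impossible. Note that $\Lambda\le w\le\bar w<\beta$ by \eqref{A}. In particular, $\Lambda\le9/4$ when $h\ne0$.

\section{Case I: $\Lambda\le3$}\label{sec4}

\subsection{A moment inequality}

\begin{lemma}\label{lemkey}
Let $(\Lambda_*,\theta)$ be $(3,1)$ or $(9/4,4/3)$. Suppose that $1<\Lambda\le\Lambda_*$, $0\le L<\Lambda$ and $0\le K\le\bK(\Lambda)$. Suppose also that $p_Te^{-\theta f}$ is nonincreasing on $[0,\infty)$. Then
\begin{equation}\label{key}
b\ge(2\mu-\mu^2)\hw-\mu^2L\rho\qquad\text{for }\mu=\frac{\Lambda-L}{\Lambda+L}.
\end{equation}
\end{lemma}

\begin{proof}
Since $K<1$, we have $m_0=0$ and $s=1+Lv+Kj$. Put $a=\mu K/4$ and $e=\mu(1+Lv)-1+2aj$. Expanding the squares gives
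\begin{equation}\label{square}
b-(2\mu-\mu^2)\hw+\mu^2L\rho=\bigl\la(\mu s-1)^2-\mu^2Kjs\bigr\ra=\bigl\la e^2-4a(j+aj^2)\bigr\ra .
\end{equation}
Regard $m=f'(x)$ as a function of $x\ge0$. The function $e^{\theta f}mv^2$ is nonnegative and vanishes at $0$. Integration by parts and the monotonicity assumption give $\int_0^\infty p_Te^{-\theta f}\,d(e^{\theta f}mv^2)\ge0$. Since $d(mv^2)=v(5v-4)\,dm$ and $v\,dx=s\,dm$, this says that
\[
\la j\ra\le-\bigl\la v(1-v)(2-\theta s)\bigr\ra .
\]
Now $j+aj^2=(1-a)j+av(1-v)(2-3v)(1+3v)$. Hence \eqref{square} is at least
\begin{equation}\label{pointwise}
\bigl\la e^2+4a(1-a)v(1-v)R\bigr\ra,\qquad\text{where }R=2-\theta s-\frac{a}{1-a}(2-3v)(1+3v).
\end{equation}
We show that the integrand is nonnegative. Let $K_*=\bK(\Lambda_*)$ and $L_*=2/\theta-1$. Thus $(K_*,L_*)$ is $(8/9,1)$ in the first case and $(65/144,1/2)$ in the second.

We first claim that
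\begin{equation}\label{Rclaim}
R\ge-\theta(L-L_*)_+v .
\end{equation}
For $v\ge2/3$ this is clear, since $R\ge2-\theta(1+Lv)$. For $v\le2/3$, we can only decrease $R$ by replacing $K$ with $K_*$ and $a/(1-a)$ with its upper bound
\[
a_*(L)=\frac{K_*(\Lambda_*-L)}{(4-K_*)\Lambda_*+(4+K_*)L}.
\]
The function $a_*$ is convex and decreasing. So it is enough to check that the resulting expression $R_*$ is nonnegative at $L=0$ and at $L=L_*$. We use $j\le1/3$ and $(2-3v)(1+3v)\le9/4$. In the first case, $a_*(0)=2/7$ and $a_*(1)=1/8$, so
\[
R_*\big|_{L=0}\ge1-\frac8{27}-\frac9{14}>0,\qquad
R_*\big|_{L=1}=\frac34-\frac{227}{72}v+\frac{91}{24}v^2>0 .
\]
In the second case, $a_*(0)<0.13$ and $a_*(1/2)<0.08$, so
\[
R_*\big|_{L=0}\ge\frac23-\frac{65}{324}-0.3>0,\qquad
R_*\big|_{L=1/2}\ge0.5-2.12v+2.52v^2>0 .
\]
Both quadratics have negative discriminant. This proves \eqref{Rclaim}, and it proves the lemma for $L\le L_*$.

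Now let $L>L_*$, so that $K\le L$. Put
\[
\delta=1-\mu(1+L)\ge\frac{L(L+2-\Lambda_*)}{\Lambda_*+L}\ge0 .
\]
Since $j\le2(1-v)^2$,
\[
-e=\delta+\mu\Bigl(L(1-v)-\frac K2j\Bigr)\ge\delta+\mu Lv(1-v),
\]
and therefore $e^2\ge4\delta\mu Lv(1-v)$. In view of \eqref{Rclaim} and $4a(1-a)\le\mu K_*$, it remains to show that $4\delta L\ge\theta K_*(L-L_*)$. In the first case,
\[
4\delta L\ge\frac{4L^2(L-1)}{3+L}\ge L-1 .
\]
In the second case, $\theta K_*=65/108<8/11$ and
\[
4\delta L\ge\frac{4L^2(4L-1)}{9+4L}\ge\frac{4L^2}{11}\ge\frac8{11}\Bigl(L-\frac12\Bigr).
\]
Thus the integrand in \eqref{pointwise} is nonnegative.
\end{proof}

\subsection{Control of the external field}

\begin{lemma}\label{lemfield}
Suppose that $\beta\ge3/2$, $w\le\beta$, $K\ge0$, $0\le L\le0.85$ and $\hw>L+7/5$. Then
\begin{equation}\label{slope}
\frac{\phi_T'(x)}{\phi_T(x)}\le\frac13\tanh\frac x3\qquad\text{for }x\ge0 .
\end{equation}
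\end{lemma}

\begin{proof}
We have $\phi_T'/\phi_T=\kappa\tanh(\kappa x)-x/T$, where $\kappa=|h|/T$. The derivative of $r\mapsto\sqrt r\tanh(\sqrt r\,x)$ lies in $[0,x]$. Hence \eqref{slope} holds whenever $h^2\le h_0^2:=T+T^2/9$.

Suppose that $|h|>h_0$. The drift of $X$ points away from the origin, so $|X_T|$ stochastically dominates $|h+B_T|$, which in turn dominates $|h_0+B_T|$. By \eqref{slope} for the field $h_0$, the corresponding function $\phi_T$ is at most $A\cosh(x/3)$, where
\[
A^2=\frac{\beta^4e^{-1-T/9}}{2\pi T}\le\frac{1}{2\pi e}\cdot\frac{\beta^3}{\beta-1}e^{-\beta(\beta-1)/9}.
\]
Here we used $T\ge\beta^2-\beta$. The derivative of the right-hand side has the sign of the concave function $9(2\beta-3)-\beta(\beta-1)(2\beta-1)$. This function is negative at $3/2$, positive at $2.8$ and negative at $2.82$. So the maximum over $\beta\ge3/2$ is attained at $3/2$ or in $[2.8,2.82]$. Evaluating there gives $A^2<7.1/(2\pi e)$, and $A<0.65$.

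The function $1-f'(x)^2$ is nonincreasing in $|x|$, and $x(m)\le\artanh m+Lm$. With $y=\frac13\artanh m$, we obtain
\[
\hw\le A\int\bigl(1-f'(x)^2\bigr)\cosh\frac x3\,dx\le12A\int_0^1m\sinh\Bigl(y+\frac{Lm}{3}\Bigr)dm .
\]
The classical integral $\int_0^1\cosh y\,dm=\pi/3$ and integration by parts give $\int_0^1m\sinh y\,dm=\pi/18$ and $\int_0^1m^2\cosh y\,dm=19\pi/162$. Consequently,
\[
\hw\le0.65\Bigl(\frac{2\pi}{3}\cosh\frac L3+\frac{38\pi}{27}\sinh\frac L3\Bigr).
\]
The right-hand side is convex in $L$. It is less than $1.37$ at $L=0$ and less than $2.245$ at $L=0.85$. So it is less than $L+7/5$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop} in Case I}

Let $w,\Lambda,z$ be as in Lemma \ref{lemKKT}, with $\Lambda\le3$. Since $w\ge\Lambda$, the inequality \eqref{B} implies
\begin{equation}\label{Bweak}
L+b<\hw .
\end{equation}

If $\rho<1$ or $\Lambda\le1$, then $K=0$ and $s=1+Lv$. If $\rho<1$, we get $\hw-b=L\la v\ra\le L\rho\le L$, contrary to \eqref{Bweak}. If $\Lambda\le1$, then \eqref{Bweak} forces $L>0$. In this case $\hw=w$ and $L+b\ge L+w/(1+L)\ge\min(w,1)\ge\Lambda$, contrary to \eqref{B}.

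From now on, $\rho\ge1$ and $\Lambda>1$. Also $L<\Lambda$ by \eqref{B}. It is enough to establish \eqref{key}. Indeed, for $L=0$ it says that $b\ge\hw$, contrary to \eqref{Bweak}. For $L>0$ we have $\hw=w$, and \eqref{key} together with \eqref{A} gives
\begin{align*}
L+b&\ge L+(2\mu-\mu^2)\Bigl(\Lambda+\frac\Lambda9(\rho-1)\Bigr)-\mu^2L\rho\\
&=\Lambda+\mu(\rho-1)\frac{(\Lambda-3L)^2}{9(\Lambda+L)}\ge\Lambda ,
\end{align*}
contrary to \eqref{B}.

If $h=0$, then $\phi_T$ decreases on $[0,\infty)$. By Lemma \ref{lemmon}(ii), $p_Te^{-f}$ is nonincreasing there, and \eqref{key} follows from Lemma \ref{lemkey} with $(\Lambda_*,\theta)=(3,1)$.

Now let $h\ne0$, so that $\Lambda\le w\le9/4$. If $\hw\le3\rho/2$, then $\la js\ra\le0$ by \eqref{CS}, and \eqref{key} follows from the first identity in \eqref{square}. So assume that $1\le\rho<2\hw/3$. Since $\hw^2\le\beta^2\rho$, this implies $\beta>3/2$.

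We claim that $b>7/5$. Put $y=\hw-3/2>0$ and $d=\hw-b$, so that $d>L$ by \eqref{Bweak}. We have $\hw^2-b\hw=d^2+bd$ and $\rho(2-3\rho/\hw)\le2(2\hw/3-\rho)$. Hence \eqref{CS} gives
\[
d^2\le b\Bigl(d(\rho-1)+2K\Bigl(\frac{2\hw}{3}-\rho\Bigr)\Bigr)\le\frac{2by}{3}\max(d,2K).
\]
Since $K\le\bK(\min(\hw,9/4))$ and $\bK$ is convex, $2K\le\frac5{18}+\frac56y$. If $b\le7/5$, then $d\ge y+0.1>\frac{14}{15}y$, so the maximum must be $2K$, and
\[
(y+0.1)^2\le\frac{14}{15}y\Bigl(\frac5{18}+\frac56y\Bigr).
\]
This is impossible, because $\frac29y^2-\frac{8}{135}y+0.01>0$ for all $y$. The claim is proved.

It follows that $\hw>L+7/5$. Also $L\le0.85$, because $\hw=w\le9/4$ when $L>0$. Thus Lemma \ref{lemfield} applies. Since $x(m)\le(1+L)\artanh m$, we have $\tanh(x/3)\le f'(x)$ for $x>0$. By \eqref{slope} and Lemma \ref{lemmon}(ii), $p_Te^{-4f/3}$ is nonincreasing on $[0,\infty)$. Now \eqref{key} follows from Lemma \ref{lemkey} with $(\Lambda_*,\theta)=(9/4,4/3)$. \qed

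\section{Case II: $\Lambda>3$}\label{sec5}

In this case $h=0$ and $\beta>3$.

\subsection{A linear bound on the density}

\begin{lemma}\label{lemgap}
Suppose that $h=0$, $\beta\ge3$, $w\le\beta$, $K\ge0$ and $\hw=w$. Suppose that $\gamma$ minimizes $\PP(w,(\cdot,L,K))$ among the order parameters bounded by $C$. Then
\[
p_T(x)\le0.65\Bigl(f(x)+\frac b2\Bigr)\qquad\text{whenever }f(x)+\frac b2>\frac1C .
\]
\end{lemma}

\begin{proof}
Write $k=0.65$. Fix $x$, and put $\theta=(f(x)+b/2)^{-1}<C$. We stop the diffusion at the time when $\gamma$ crosses the level $\theta$,
\[
\tau=\inf\{t:\gamma(t)>\theta\}\wedge T .
\]
Define $\Pi(t)=\phi_T(0)\,p_t(0)/\phi_t(0)$ for $0<t\le T$, and $\Pi(0)=\phi_T(0)$. We will show that
\begin{align}
p_T(x)&\le\Pi(\tau)\,e^{\theta(f(x)-\Phi(\tau,0))},\label{upper}\\
\Phi(\tau,0)+\frac b2&\ge\frac{\Pi(\tau)}{k}.\label{lower}
\end{align}
Together they give $p_T(x)\le\Pi(\tau)e^{1-\theta\Pi(\tau)/k}\le k/\theta$, which is the claim.

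\medskip\noindent\emph{Step 1: proof of \eqref{upper}.}
For $\tau=T$, this follows from Lemma \ref{lemmon}(ii). Let $\tau<T$, and let
\[
dY_t=1_{\{t>\tau\}}(\gamma(t)-\theta)\Phi_x(t,Y_t)\,dt+dB_t,\qquad Y_0=0 .
\]
Start $X$ and $Y$ from the same point $y$ at time $\tau$. By Girsanov's theorem and It\^o's formula, the law of $X$ on $[\tau,T]$ has density
\[
\exp\Bigl(\theta\bigl(f(Y_T)-\Phi(\tau,y)\bigr)-\frac\theta2\int_\tau^T(\gamma-\theta)\Phi_x(t,Y_t)^2dt\Bigr)\le e^{\theta(f(Y_T)-\Phi(\tau,y))}
\]
with respect to the law of $Y$. Since $\gamma(\tau-)\le\theta$, Lemma \ref{lemmon}(ii) shows that $e^{-\theta\Phi(\tau,y)}$ times the law of $X_\tau$ is at most $e^{-\theta\Phi(\tau,0)}\Pi(\tau)/\phi_T(0)$ times the law of $Y_\tau=B_\tau$. For $\tau=0$ this is trivial.

It remains to check that the density of $Y_T$ is at most $(2\pi T)^{-1/2}$. Condition on the bridge $B_t-tB_T/T$. The drift of $Y$ is nondecreasing in space, so raising $B_T$ by $\delta>0$ raises $Y_T$ by at least $\delta$. Hence the conditional density of $Y_T$ is bounded by the maximum of the density of $B_T$. This proves \eqref{upper}.

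\medskip\noindent\emph{Step 2: the optimality of $\gamma$.}
Regard $\gamma$ as the distribution function of a measure of mass $C$ on $[0,T]$, with the missing mass placed at $T$. The point $\tau$ belongs to its support. By Lemma \ref{lemder} and Fubini's theorem, every point of the support minimizes $\Xi(t)=\int_t^T\Delta$ on $[0,T]$. We have $\Delta(0)=0$ because $h=0$, and $\Delta(T)=0$ because $\hw=w$. So $\Delta$ vanishes on the whole support, and
\[
\int_\tau^T\gamma\,d\Delta=\int\bigl(\Delta(T)-\Delta(r\vee\tau)\bigr)\gamma(dr)=0 .
\]
By \eqref{ito}, this gives
\begin{equation}\label{bid}
b(\tau)-b=\int_\tau^T\gamma\,dt .
\end{equation}
If $\tau<T$, then $\Delta'(\tau)=-\Xi''(\tau)\le0$. If $\tau=T$, there are times $t_n\uparrow T$ with $\Delta'(t_n)\le0$, since otherwise $\Xi$ would be negative just before $T$.

\medskip\noindent\emph{Step 3: proof of \eqref{lower}.}
Let $t<T$ satisfy $\Delta'(t)\le0$. Write $\chi=\Phi_{xx}(t,\cdot)$ and $\Pi=\Pi(t)$. By Lemma \ref{lemmon}(iii), the ratio $p_t/\phi_t$ is smallest at $0$, where it is at most $1$. Thus $\Pi\le\phi_T(0)$. By Lemma \ref{lemmon}(i), $\e\chi(B_t)^n\ge\e\chi(B_T)^n$. Therefore, for $n=1,2$,
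\[
\beta^2\e\chi(X_t)^n\ge2\Pi\int_0^\infty\chi(y)^ne^{-y^2/(2T)}dy .
\]
Since $\beta^2/T\le3/2$, we have $\Pi^2/(2T)\le9/(16\pi)<0.18$. The function $\nu(u)=\Pi\chi(\Pi u)$ is a probability density on $[0,\infty)$. The cases $n=2$ and $n=1$ give, respectively,
\[
\int\nu^2e^{-0.18u^2}du\le\frac12,\qquad
\frac{b(t)}2+\int_0^\infty y\chi(y)\,dy\ge\Pi\int\bigl(u+e^{-0.18u^2}\bigr)\nu\,du .
\]
On $[0,2]$ we have $e^{0.18u^2}\le1+0.27u^2$. By the Cauchy--Schwarz inequality,
\[
\int u\nu\,du\ge2-\int_0^2(2-u)\nu\,du\ge2-\Bigl(\frac12\int_0^2(2-u)^2(1+0.27u^2)\,du\Bigr)^{1/2}>0.78 .
\]
The inequality $1-e^{-y}\le y/(1+y/2)\le\sqrt{y/2}$ gives $e^{-0.18u^2}\ge1-0.3u$. Since $1+0.7\cdot0.78>1/k$, we conclude that
\begin{equation}\label{atcontact}
\frac{b(t)}2+\int_0^\infty y\chi(y)\,dy\ge\frac{\Pi(t)}k .
\end{equation}
As $y\to\infty$, we have $\Phi(t,y)-y\to\frac12\int_t^T\gamma$. Hence
\[
\Phi(t,0)=\frac12\int_t^T\gamma+\int_0^\infty y\chi(y)\,dy .
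\]
If $\tau<T$, then \eqref{lower} follows from this identity, \eqref{bid} and \eqref{atcontact} at $t=\tau$. If $\tau=T$, take $t=t_n$ and pass to the limit.
\end{proof}

\subsection{Proof of Proposition \ref{prop} in Case II}

Let $w,\Lambda,z$ be as in Lemma \ref{lemKKT}, with $\Lambda>3$. Then
\begin{equation}\label{caseII}
\hw=w=\Lambda+\frac\Lambda2(\rho-1)_+,\qquad L<\Lambda-b .
\end{equation}

We first show that $b\ge b_0:=5/\Lambda$. We may assume that $b<\Lambda$. If $\rho<1$, then $K=0$ and $w=\Lambda$, so \eqref{CS} gives $\Lambda^2\le b(2\Lambda-b)$, which is impossible. Thus $\rho\ge1$, and \eqref{caseII} gives $w^2/\rho\ge\Lambda^2$ and $w/\rho\le\Lambda$. Dividing the first inequality in \eqref{CS} by $\rho$, we obtain
\[
(\Lambda-b)^2\le b\,\bK(\Lambda)\Bigl(2-\frac3\Lambda\Bigr).
\]
If $b<b_0$, this implies $(\Lambda^2-5)^2<5(2\Lambda-3)\bK(\Lambda)$. However, with $y=\Lambda-3>0$,
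\[
(\Lambda^2-5)^2-5(2\Lambda-3)\bK(\Lambda)=\frac83-\frac{53}{9}y+\frac{13}{2}y^2+7y^3+y^4>0 .
\]
So $b\ge b_0$. Since $f\ge0$ and $\Lambda<\beta$, Lemma \ref{lemgap} with $C=1+\beta$ now applies at every $x$.

Put $L_0=\Lambda-b_0>0$. For $0<v\le2/\Lambda$, define
\begin{align*}
G(v)&=\frac12\log\frac4v+L_0\Bigl(1-\frac v2\Bigr)+\frac{b_0}2-Kv\Bigl(1-\frac{3v}4\Bigr),\\
S(v)&=(1+L_0v)\Bigl(1+\frac v2+v^2\Bigr)+2Kv(1-v).
\end{align*}
On this range $v\le2/3$, so $(1-v)^{-1/2}\le1+v/2+v^2$. Also $2-3v\le2(1-v)^{3/2}$ by convexity. Together with \eqref{fform}, \eqref{caseII} and $b\ge b_0$, these inequalities give
\[
f(x(m))+\frac b2\le G(v),\qquad\frac sm\le S(v)\qquad\text{for }m>m_0,\ v\le2/\Lambda .
\]
The function $G$ is decreasing. It is positive, because $K\le\Lambda^2/2$ gives $G(2/\Lambda)\ge\frac12\log6+\frac12-\frac{b_0}2>0$. The function $S$ is positive and increasing. Indeed, $S'\ge\frac12+2v-2K(2v-1)$, and the last term matters only when $v>1/2$ and $\Lambda<4$. In that case
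\[
K(2v-1)\le\Bigl(\frac89+\frac72(\Lambda-3)\Bigr)\frac{4-\Lambda}{3}<0.6 .
\]

Let $V$ be a random variable with density $\Lambda(1-\Lambda v/2)$ on $[0,2/\Lambda]$. We use \eqref{caseII}, Lemma \ref{lemgap}, the change of variables $2|dm|=|dv|/m$, and Chebyshev's association inequality, in this order:
\begin{equation}\label{test}
\begin{aligned}
\frac\Lambda2\le w-\frac\Lambda2\rho=\Bigl\la s\Bigl(1-\frac{\Lambda v}2\Bigr)\Bigr\ra
&\le\frac{0.65}{\Lambda}\,\e\,G(V)S(V)\\
&\le\frac{0.65}{\Lambda}\,\e G(V)\,\e S(V)\le\frac{0.65}{6\Lambda}\,\Sigma^2 .
\end{aligned}
\end{equation}
Here $\Sigma=\e G(V)+\frac32\e S(V)$, and the last step is the inequality of arithmetic and geometric means. We have
\[
\e V=\frac2{3\Lambda},\qquad\e V^2=\frac2{3\Lambda^2},\qquad\e V^3=\frac4{5\Lambda^3},\qquad\e\log\frac4V=\log(2\Lambda)+\frac32 .
\]
Therefore
\begin{align*}
\Sigma={}&\frac12\log(2\Lambda)+\frac94+\frac1{2\Lambda}+\frac1{\Lambda^2}+\frac{b_0}2\\
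&+L_0\Bigl(1+\frac2{3\Lambda}+\frac1{2\Lambda^2}+\frac6{5\Lambda^3}\Bigr)+K\Bigl(\frac4{3\Lambda}-\frac3{2\Lambda^2}\Bigr).
\end{align*}
The coefficient of $K$ is positive, so we may replace $K$ with $\bK(\Lambda)$. This gives
\[
\Sigma\le\frac{5\Lambda}3+\frac12\log(2\Lambda)+\frac{13}6-\frac{341}{54\Lambda}+\Bigl(\frac{257}{60\Lambda^2}-\frac5{2\Lambda^3}-\frac6{\Lambda^4}\Bigr).
\]
For $\Lambda\ge3$, the expression in parentheses is at most $1/\Lambda$. By concavity, $\frac12\log(2\Lambda)\le0.54+\Lambda/8$. Hence
\[
\Sigma\le1.792\Lambda+2.71-\frac{5.31}{\Lambda}<2.148\Lambda ,
\]
where we used $0.356\Lambda+5.31/\Lambda\ge2\sqrt{0.356\cdot5.31}>2.74$. Since $0.65\cdot2.148^2<3$, this contradicts \eqref{test}. The proof of Proposition \ref{prop} is complete. \qed

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

We need one more fact about the Parisi measure.

\begin{lemma}\label{lemwP}
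For all $\beta$ and $h$, we have $\wP\le9/4$.
\end{lemma}

\begin{proof}
Suppose that $\wP>9/4$. Then $\qp>0$, and we work at $(\wP,\zP)$, where $f=\log2\cosh$. By \eqref{stable}, $\beta\ge\wP$, so Lemma \ref{lemfield} applies. Together with Lemma \ref{lemmon}(ii), it shows that $p_T(x)/(\cosh x\cosh(x/3))$ is nonincreasing on $[0,\infty)$. So is $\sech^2x$, and Chebyshev's association inequality gives
\[
\frac{\rho}{\wP}=\frac{\int p_T\sech^4x\,dx}{\int p_T\sech^2x\,dx}\ge\frac{\int\sech^3x\cosh(x/3)\,dx}{\int\sech x\cosh(x/3)\,dx}=\frac49 .
\]
The last equality follows from $\sech''=\sech-2\sech^3$. Since $\rho\le1$, we get $\wP\le9/4$, a contradiction.
\end{proof}

For $0<\delta<1$, let $\Theta_\delta m$ be the vector with coordinates $\pm\sqrt{1-(1-\delta)(1-m_i^2)}$, where the sign is that of $m_i$ (and is $+$ if $m_i=0$). This map multiplies $w_N$ by $1-\delta$ and $\rho_N$ by $(1-\delta)^2$. It moves each coordinate by at most $\sqrt\delta$. The expected operator norm of $(g_{ij})$ is $O(\sqrt N)$ and $I$ is uniformly continuous, so
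\begin{equation}\label{shrink}
\lim_{\delta\downarrow0}\sup_N\e\sup_m\bigl|\FT(\Theta_\delta m)-\FT(m)\bigr|=0 .
\end{equation}
We also use that the supremum of $\FT$ over any deterministic set concentrates around its mean. Thus, as $N\to\infty$, the expected supremum over a fixed finite union of sets is the largest of the expected suprema, up to $o(1)$.

\medskip\noindent\textbf{Upper bound.}
If $\rho_N(m)\le1$, then $w_N(m)\le\min(\beta,\beta^2)$. By \eqref{shrink}, it is enough to bound the supremum over $\{\rho_N\le1,\ w_N\le\bar w\}$ for each $\bar w<\min(\beta,\beta^2)$. For Theorem \ref{thm2} we may also assume that $\bar w\le9/4$.

Fix $\eta>0$. By \eqref{cp}, the limiting expected supremum over $\{w_N\le\wP+\eps\}$ is at most $F+\eta$ for some $\eps>0$. If $\bar w\le\wP$, we are done. Otherwise, for each $w\in[\wP,\bar w]$, Proposition \ref{prop} provides $z$ with $K\ge0$ and $\PP(w,z)<\beta^2(F+\eta)$. By \eqref{guerra}, the same bound $F+\eta$ holds for the limit superior of the expected supremum over the points with $\rho_N\le1$ and $w_N$ in a neighborhood of $w$. Finitely many of these neighborhoods cover $[\wP,\bar w]$. Letting $\eta\downarrow0$ proves the upper bound in both theorems.

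\medskip\noindent\textbf{Lower bound.}
It is enough to treat the smaller set, which is the one in Theorem \ref{thm2}. If $\qp=0$, then $h=0$, $\beta\le1$ and $F=\log2+\beta^2/4=\FT(0)$. In this case the claim follows from \eqref{shrink} at $m=0$.

Let $\qp>0$ and fix $\delta\in(0,1)$. By Lemma \ref{lemder} and \eqref{stable}, as $K\uparrow0$,
\[
\PP\bigl(\wP,(\ap(\cdot/\beta^2),0,K)\bigr)=\beta^2F+\frac K4(1-\rho)+o(|K|)\le\beta^2F+o(|K|).
\]
Fix $K<0$ so close to $0$ that the error term is less than $|K|\delta/8$. By \eqref{guerra}, for all small $\eps$,
\[
\limsup_{N\to\infty}\e\sup_{|w_N(m)-\wP|\le\eps,\ \rho_N(m)\ge1+\delta}\FT(m)\le F-\frac{|K|\delta}{8\beta^2}.
\]
Comparing this with \eqref{cp}, we see that
\[
\liminf_{N\to\infty}\e\sup_{|w_N(m)-\wP|\le\eps,\ \rho_N(m)<1+\delta}\FT(m)\ge F .
\]
For $m$ in the last set, $\rho_N(\Theta_\delta m)<1$. By Lemma \ref{lemwP}, also $w_N(\Theta_\delta m)\le(1-\delta)(9/4+\eps)\le9/4$ when $\eps$ is small. Letting $\delta\downarrow0$ and using \eqref{shrink} finishes the proof. \qed

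\end{document}
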